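\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Rp}{\mathfrak{R}^{+}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\tilde{r}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Local obstructions to Poincar\'e-Einstein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\geq 4$ there is an open set of positive conformal classes on $S^n$ which bound no Poincar\'e-Einstein metric on the ball $B^{n+1}$. When $n\geq 8$, every closed $n$-manifold carries conformal classes which bound no Poincar\'e-Einstein manifold of any topology, and such classes occur in every component of its space of metrics of positive scalar curvature.
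\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the interior of a compact $(n+1)$-manifold $\overline X$ with boundary $M$, $n\geq3$. A metric $g$ on $X$ is \emph{Poincar\'e-Einstein} if $Ric_g=-ng$ and $x^2g$ extends to a $C^2$ metric on $\overline X$ for some defining function $x$. The conformal class $[\gamma]$ induced on $M$ is the \emph{conformal infinity}. We always assume that $\gamma$ is smooth, and we call $(X,g)$ a \emph{filling} of $\gamma$.

Graham-Lee \cite{GL} filled all metrics near the round metric of $S^n$ on the ball, and Witten \cite{W} expected this to fail far from the round metric. Gursky-Han \cite{GH} confirmed this for $n=7$: infinitely many components of the space $\Rp(S^7)$ of metrics of positive scalar curvature (PSC) contain metrics with no filling on $B^8$. Gursky-Han-Stolz \cite{GHS} extended the result to any given spin manifold $\overline X$ of dimension $4k\geq8$ with PSC boundary. They asked whether a positive conformal class on a null-bordant manifold always has a filling on \emph{some} $X$, and showed that their index obstruction cannot decide this. Spin fillings are also obstructed for certain metrics with Killing spinors \cite{AD,HM}, such as the non-round Sasaki-Einstein metrics on odd-dimensional spheres \cite{BGK}. In the opposite direction, by the recent preprints of Loren \cite{Lo} and Mazurowski-Wang-Yao-Zhou \cite{MWYZ}, which build on Anderson \cite{A2} and Chang-Ge \cite{CG}, every positive class on $S^3$ has a filling on $B^4$.

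Our main result shows that this fails in every higher dimension.

\begin{theorem}\label{Main}
For every $n\geq4$ there is a non-empty open set of metrics in $\Rp(S^n)$ which have no filling on $B^{n+1}$. For $n=4$ these metrics have no filling on any spin manifold.
\end{theorem}

For $n\geq5$ the obstruction is contained in a coordinate ball of the boundary. It needs neither a spin structure nor positivity of the Yamabe invariant, and it gives much more.

\begin{theorem}\label{Main2}
Let $M$ be a closed $n$-manifold.

$\mathrm{(i)}$ If $n\geq5$, then for each $m$ there is a non-empty open set of metrics on $M$ all of whose fillings satisfy $\dim H_{\lfloor (n+1)/2\rfloor}(X;\mathbb Z_2)\geq m$. In particular, every compact manifold of dimension at least six with non-empty boundary has boundary metrics which cannot be filled on it.

$\mathrm{(ii)}$ If $n\geq8$, there is a non-empty open set of metrics on $M$ which have no filling at all.

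In both cases the open set meets every component of $\Rp(M)$.
\end{theorem}

Thus the question of \cite{GHS} has a negative answer on $S^n$, $n\geq8$, even in the component of the round metric. On other manifolds there are explicit counterexamples in every dimension $n\geq3$: take $F=\mathbb{RP}^2$ in the following.

\begin{theorem}\label{Main3}
Let $F$ be a closed connected PSC manifold which is not a boundary, and let $k\geq1$. For all large $R$, the product of $F$ with the sphere $S^k(R)$ of radius $R$ has no filling.
\end{theorem}

The proofs rest on a collar theorem. Suppose that $M$ contains a copy of a closed manifold $N$ from which a very thin tube of sufficiently high codimension has been removed. Then every filling of $M$ contains \emph{all} of $N$ as a hypersurface, whatever the rest of $M$ may be. We use the boundary values of distance functions, following Dutta-Javaheri \cite{DJ} and Li-Qing-Shi \cite{LQS}. The idea of combining these with the sharp Euclidean Sobolev inequality comes from the four-dimensional Liouville theorems of \cite{CG,Lo,MWYZ}. For $n=4$ we also need an obstruction to smoothing a hyperbolic orbifold along a closed geodesic. Obstructions for isolated singularities are due to Biquard, Ozuch, Huang-Ozuch and Yao \cite{Bi,O,HO,Y}.

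Section \ref{SecDist} treats distance functions, and Section \ref{SecCollar} proves the collar theorem. Theorems \ref{Main2} and \ref{Main3} are proved in Section \ref{SecObs}, and the case $n=4$ of Theorem \ref{Main} in Section \ref{SecFour}. Throughout, $n$ is the dimension of the boundary, and we pass to subsequences without comment.

\section{Distance functions and the conformal laplacian}\label{SecDist}

Put $s=\frac{n-2}2$, $2^*=\frac{2n}{n-2}$, $c_n=\frac{n(n-2)}4$, $\omega_n=\Vol(S^n)$, and $L_\gamma=-\Delta_\gamma+\frac{n-2}{4(n-1)}R_\gamma$. Until Section \ref{SecFour}, $\|\cdot\|$ is the $L^{2^*}$ norm. For a point $y$ of a Riemannian manifold and $z>0$, let
\[
U_a=\Big(\frac{2z}{z^2+d(y,\cdot)^2}\Big)^{s},\qquad a=(y,z).
\]
On closed manifolds we set $U_a=0$ outside $B_1(y)$. On $\R^n$ these are the Sobolev extremals, and $\|U_a\|^{2^*}=\omega_n$. If we regard $a$ as a point of the upper half-space $\HH^{n+1}$, then $-s^{-1}\log U_a(y')$ is the Busemann function of $y'$, and $\sup|\log (U_a/U_b)|=s\,d(a,b)$.

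We will use the following facts about noncollapsed limits of Einstein manifolds with bounded Einstein constants. Volumes converge. The regular set is open and connected, the limit is its completion, and the convergence there is smooth \cite{A,CC}. In a unit ball, the $\eta$-neighborhood of the set where the curvature scale is at most $\eta$ has volume $O(\eta^4)$ \cite{CN,JN}.

Let $(X,g)$ be a filling of $\gamma$. By \cite{CDLS}, near $M$ we can write $g=x^{-2}(dx^2+\gamma_x)$, with $\gamma_x$ polyhomogeneous, $\gamma_x=\gamma+O(x^2)$, and $x\partial_x\log dV_{\gamma_x}=-\frac{R_\gamma}{2(n-1)}x^2+O(x^3)$. For $p\in X$ define
\[
u_p(y)=\lim_{x\to0}\Big(\frac{2}{x}\,e^{-d(p,(y,x))}\Big)^{s},\qquad
\theta(p)=\lim_{R\to\infty}\frac{\Vol B_R(p)}{\Vol B_R^{\HH}}\leq1 .
\]
Part (i) of the next lemma is essentially known \cite{DJ,LQS}. We follow the proof given for $n=3$ in \cite{MWYZ}.

\begin{lemma}\label{Visual}
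$\mathrm{(i)}$ $u_p$ is positive and Lipschitz, $\|u_p\|^{2^*}=\omega_n\theta(p)$, and weakly
\begin{equation}\label{sub}
L_\gamma u_p\leq c_nu_p^{2^*-1}.
\end{equation}

$\mathrm{(ii)}$ $u_q\leq e^{s\,d(p,q)}u_p$. For each $y\in M$, equality holds at $y$ for all $q$ on some ray from $p$.

$\mathrm{(iii)}$ If $p=(y,z)$ in the coordinates above, then $\|u_p-U_{(y,z)}\|\to0$ uniformly as $z\to0$.
\end{lemma}

\begin{proof}
On a thin collar not containing $p$, the function $\tau=-\log x$ has Hessian $(1+O(x^2))(g-d\tau^2)$. A geodesic from $p$ enters the collar with $\tau'\geq0$ and then satisfies $\tau''=(1+O(x^2))(1-\tau'^2)$, so that $1-\tau'^2\leq Cx^2$. Let $d=d(p,\cdot)$ and $U=(2e^{-d}/x)^s$. It follows that $\log U$ is Lipschitz up to $x=0$ and $|\partial_xU|\leq Cx$. Near $M$ the ball $B_R(p)$ is given by $x\geq 2e^{-R}U^{-1/s}$, and integration gives the formula for $\|u_p\|$.

By laplacian comparison, $\Delta_ge^{-sd}\geq(s^2-ns\coth d)e^{-sd}$ weakly. In terms of $U$ this reads
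\[
-\Delta_{\gamma_x}U+\tfrac{n-2}{4(n-1)}R_\gamma U\leq c_nU^{2^*-1}+x\partial_x(x^{-1}\partial_xU)+O(x).
\]
Test against $\varphi(y)\beta(\tau)$, where $\varphi,\beta\geq0$, $\int\beta\,d\tau=1$, $\int|\beta'|\,d\tau\to0$, and the support of $\beta$ moves to infinity. Since $x^{-1}\partial_xU$ is bounded, we get \eqref{sub}.

Part (ii) is the triangle inequality, and the ray is a limit of segments from $p$ to $(y,x)$. For (iii), using hyperbolic geodesics in local coordinates as comparison paths gives $u_p\geq(1-o(1))U_{(y,z)}$ on $B_{Rz}(y)$ for each fixed $R$. Now use $\|u_p\|^{2^*}\leq\omega_n$.
\end{proof}

Inequality \eqref{sub} and the bound on $\|u_p\|$ give local $H^1$ bounds. Hence \eqref{sub} passes to weak limits when the metrics converge locally in $C^2$.

\begin{lemma}\label{Remove}
Let $Y=\R^n$, or $Y=F\times\R^k$ with $F$ closed and PSC. Let $Z\subset Y$ be empty, or respectively an affine subspace or a submanifold $S_0\times\R^k$, of codimension at least $\frac{4n}{n+2}$. Suppose that $0\leq u\in L^{2^*}(Y)$ is non-zero and satisfies \eqref{sub} on $Y\setminus Z$. Then $u\leq v$, where $v$ is the finite energy solution of $Lv=c_nu^{2^*-1}$, and $\|u\|\geq m_0(Y)>0$. If $Y=\R^n$ and $\|u\|^{2^*}\leq\omega_n$, then $u=U_a$ for some $a$.
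\end{lemma}

\begin{proof}
Cut off a test function at distance $\eta$ from $Z$. By the codimension assumption, the derivatives of the cut-off of order one and two are locally bounded in $L^{2n/(n+2)}$, the dual of $L^{2^*}$. Their supports shrink to $Z$, so \eqref{sub} holds on $Y$. Then $(u-v)_+$ is a subsolution of $L$ lying in $L^{2^*}$, hence zero. If $\sigma>0$ is the Sobolev constant of $L$, then
\[
\sigma\|u\|\|v\|\leq\sigma\|v\|^2\leq\int vLv\leq c_n\|u\|^{2^*-1}\|v\|,
\]
which gives the lower bound. On $\R^n$ we have $\sigma=c_n\omega_n^{2/n}$. So under the last hypothesis equality holds throughout, and $u=v$ is an extremal.
\end{proof}

\begin{proposition}\label{Blowup}
Let $X_i$ be fillings of $(M_i,\gamma_i)$. Suppose that open subsets of $(M_i,\gamma_i)$ converge in $C^2_{loc}$ to $\R^n\setminus Z$, with $Z$ as above, and that $u_{p_i}$ has a non-zero weak limit there. Then $(X_i,p_i)$ converges smoothly to hyperbolic space. The limit can be identified with the upper half-space so that $u_{q_i}\to U_q$ strongly in $L^{2^*}$ whenever $q_i\to q$.
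\end{proposition}

\begin{proof}
By Lemma \ref{Remove} the limit is some $U_a$. So no mass is lost, the convergence is strong, and $\theta(p_i)\to1$. By the Bishop-Gromov inequality and \cite{A,CC}, $(X_i,p_i)\to\HH^{n+1}$ smoothly. By Lemma \ref{Visual}(ii) the same reasoning applies to any $q_i\to q$. We obtain a $1$-Lipschitz map $f$ to the upper half-space with $u_{q_i}\to U_{f(q)}$.

For almost every $y$ we have $u_{q_i}(y)\to U_{f(q)}(y)$, first for a countable dense set of $q$ and then, by equicontinuity, for all $q$. The rays of Lemma \ref{Visual}(ii) converge to a ray from $q$ which $f$ maps isometrically onto the ray from $f(q)$ to $y$. Taking limits, every ray from $f(q)$ has such a lift. Since $f$ is $1$-Lipschitz, lifting does not decrease angles. A distance non-decreasing self-map of $S^n$ is a surjective isometry, so $f$ is an isometry.
\end{proof}

\section{Collars in Poincar\'e-Einstein manifolds}\label{SecCollar}

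We consider a family of closed Riemannian $n$-manifolds $(N,h)$ with closed submanifolds $S$, possibly empty, whose components have codimension at least $\frac{4n}{n+2}$. Codimension four always suffices, and codimension three suffices if $n\leq6$. We assume that the pairs $(N,S)$ have uniformly bounded geometry. Let
\[
\varrho=\min\{1,d(\cdot,S)\},\qquad K_\eps=\{\varrho\geq\eps\}.
\]
We say that $(M,\gamma)$ \emph{$\eps$-contains} $(N,S)$ if there is an embedding $K_\eps\subset M$ with $\|\gamma-h\|_{C^2(K_\eps)}<\eps$. This is an open condition on $\gamma$. Below, norms are taken over $K_\eps$. Give $H=N\times(0,\infty)$ the metric $z^{-2}(dz^2+h)$, and let
\[
A=\{(y,z)\in H:\ z\leq\lambda,\ z+\varrho(y)\geq\eps/\lambda\}.
\]
If $\eps<\lambda^2$, then $A$ contains all of $N\times\{\lambda\}$.

\begin{theorem}\label{Collar}
There is $\eta_0=\eta_0(n)>0$ such that for each $\eta>0$ and all sufficiently small $\lambda$ the following holds. If $\eps<\lambda^2$ and $X$ fills a metric which $\eps$-contains $(N,S)$, then there is a smooth embedding $\Phi$ of a neighborhood of $A$ into $X$ such that:

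$\mathrm{(1)}$ $\Phi$ is locally $(1+\eta)$-bi-Lipschitz. For $a\in A$ we have $\|u_{\Phi(a)}-U_a\|<\eta$, and the injectivity radius at $\Phi(a)$ is at least one.

$\mathrm{(2)}$ $\Phi|_A$ extends continuously to $z=0$ by $\Phi(y,0)=y\in M$.

$\mathrm{(3)}$ If $a\in A$ and $\|u_p-U_a\|\leq\eta_0$, then $d(p,\Phi(a))<\frac12$.
\end{theorem}

\begin{proof}
Choose $\eta_0<\frac12\omega_n^{1/2^*}$ so that on $\R^n$ the inequality $\|U_a-U_b\|\leq3\eta_0$ implies $d(a,b)<\frac18$. Say that $p$ \emph{matches} $a$ if $\|u_p-U_a\|\leq\eta_0$. In this proof $o(1)$ denotes a quantity tending to zero with $\lambda$, uniformly in all other data.

If $p$ matches $a\in A$, there is an embedding $\phi:B_{10}(a)\to X$ such that $\phi^*g$ is smoothly $o(1)$-close to the metric of $H$, and
\[
\|u_{\phi(b)}-U_b\|=o(1)\ \text{ for all } b,\qquad d(p,\phi(a))<\tfrac14 .
\]
Indeed, take a sequence with $\lambda\to0$ and $a=(y,z)$, and rescale $N$ at $y$ by $z^{-1}$. By the definition of $A$, either $N\setminus K_\eps$ escapes to infinity, or $\eps/z\to0$ and $N\setminus K_\eps$ shrinks to an affine subspace. The limit of $u_p$ is non-zero, so Proposition \ref{Blowup} applies. We call such a $\phi$ a \emph{chart} at $a$.

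If two charts satisfy $\phi(b)=\phi'(b')$, then $\|U_b-U_{b'}\|=o(1)$, so $d(b,b')=o(1)$. Therefore two charts at $a$ either have centers at distance at least five, or are $o(1)$-close in $C^1$ on $B_3(a)$. In the second case we call them equivalent. Since $\phi(b)$ matches $b$, a chart at $a$ determines a unique class of charts at each nearby point of $A$. Thus the classes form a covering space of $A$.

This covering has exactly one sheet. To see it, keep $X$ fixed and let $a=(y,z)$ with $\varrho(y)\geq\lambda$ and $z\to0$; every component of $A$ contains such points. By Lemma \ref{Visual}(iii), the point of $X$ with coordinates $(y,z)$ matches $a$. If $p$ is any point matching $a$, then $\sup u_p\to\infty$, so $p$ tends to $M$. By Lemma \ref{Visual}(iii) again, $p$ lies within distance one of $(y,z)$.

We now patch the charts by a partition of unity and the center of mass. The resulting map $\Phi$ is locally $C^1$-close to a chart. It is injective, because $\Phi(a)=\Phi(b)$ forces $d(a,b)=o(1)$. Properties (1) and (3) follow, and (2) follows from the preceding paragraph.
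\end{proof}

When $N$ has positive scalar curvature, the hypersurface $\Phi(N\times\{\lambda\})$ bounds. This is a local form of the connectedness theorem of Witten-Yau \cite{WY}.

Suppose that every pointed limit of a sequence $(N_i,S_i)$ is $(F\times\R^k,S_0\times\R^k)$, with $F$ closed and PSC. Fix $\eta<\min\{\eta_0,m_0(F\times\R^k)\}$ and a corresponding $\lambda$. Let $X_i$ fill a metric which $\eps_i$-contains $(N_i,S_i)$, where $\eps_i\to0$, and put $\Sigma_i=\Phi(N_i\times\{\lambda\})$. By the \emph{limit of $u_{p_i}$ at $y_i$} we mean its weak limit on the pointed limit of $(N_i,y_i)$.

\begin{proposition}\label{Core}
$\mathrm{(a)}$ The limit of $u_{p_i}$ at $y_i$ is non-zero if and only if $d(p_i,\Phi(y_i,\lambda))$ is bounded. If $p_i=\Phi(a_i)$ with $a_i\in A$, this holds only if $d(a_i,(y_i,\lambda))$ is bounded.

$\mathrm{(b)}$ There is $d_0$ such that for large $i$, $\Sigma_i$ bounds a compact domain $\CC_i\subset X_i$ which lies on the side opposite to $\Phi(A)$ and within distance $d_0$ of $\Sigma_i$.
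\end{proposition}

\begin{proof}
The `if' part of (a) follows from Theorem \ref{Collar}(1) and Lemma \ref{Visual}(ii). If $d(a_i,(y_i,\lambda))\to\infty$, then $U_{a_i}$ has limit zero. The limit of $u_{\Phi(a_i)}$ then has norm at most $\eta<m_0$, so it vanishes. This proves the second statement of (a).

Next we claim that for large $i$,
\begin{equation}\label{point}
u_p(y)\leq Ce^{-s\,d(p,\Phi(A))}\varrho(y)^{-s}\qquad\text{if } p\notin\Phi(A),\ \varrho(y)\geq4\eps_i/\lambda .
\end{equation}
By moving $p$ along the ray of Lemma \ref{Visual}(ii), it suffices to bound $\varrho^su_p$. Suppose that $\varrho(y)^su_p(y)\to\infty$ along a sequence. Let $y'$ maximize $(\frac12\varrho(y)-d(y,\cdot))_+^s\,u_p$, and rescale at $y'$ so that $u_p(y')=1$. The rescaled functions are bounded on balls exhausting $\R^n$, and by the mean value inequality their limit is non-zero. By Proposition \ref{Blowup}, $p$ matches a point $a$ with $B_1(a)\subset A$. Then $p\in\Phi(A)$ by Theorem \ref{Collar}(3). This contradiction proves \eqref{point}.

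Suppose that $u_{p_i}$ has a non-zero limit $u$ at $y_i$, and $d(p_i,\Phi(A))\geq d>0$. With $v$ as in Lemma \ref{Remove}, \eqref{point} gives
\[
\int vLv=c_n\int u^{2^*-1}v\leq Ce^{-2d}\int\varrho^{-2}v^2 .
\]
Since $S_0$ has codimension at least three, Hardy's inequality bounds $d$. Thus
\begin{equation}\label{depth}
\limsup d(p_i,\Phi(A))<d_0
\end{equation}
for a constant $d_0$ independent of the points. If $q_i\in\Phi(A)$ is nearest to $p_i$, then $u_{q_i}$ also has a non-zero limit at $y_i$. This completes the proof of (a).

The set $\Phi(A)$ is closed in $X_i$. Its boundary consists of $\Sigma_i$ and of a part with $z\leq\eps_i/\lambda$, whose distance from $\Sigma_i$ tends to infinity by (a). So by \eqref{depth}, for large $i$ every $p\notin\Phi(A)$ with $d(p,\Sigma_i)\leq d_0+1$ has $d(p,\Sigma_i)<d_0$. These points together with $\Sigma_i$ form $\CC_i$.
\end{proof}

\begin{corollary}\label{NoFill}
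Let $F$ be closed, connected, PSC, and not a boundary. Let $N=F\times S^k(R)$ and $S=S_0\times S^k(R)$, with the codimension condition above; for $k=0$ read $S^k$ as a point. If $R$ is large and $\eps$ is small, then no metric which $\eps$-contains $(N,S)$ has a filling.
\end{corollary}

\begin{proof}
Otherwise Proposition \ref{Core} applies to a sequence with $R_i\to\infty$ and $\eps_i\to0$. If $k=0$, then $F=\partial\CC_i$, a contradiction. If $k\geq1$, send each point of a unit net in $\CC_i$ to a nearest point of $\Sigma_i\cong N_i$, and then project to the unit sphere $S^k$. By (a), neighboring points of the net have images at distance $O(R_i^{-1})$. Averaging and normalizing, we get a map $\CC_i\to S^k$ which on $\Sigma_i$ is close to the projection. After a homotopy it is smooth and equals the projection on $\Sigma_i$. A regular fiber is then a compact manifold with boundary $F$.
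\end{proof}

\section{Obstructions to fillings}\label{SecObs}

Theorem \ref{Main3} is the case $S_0=\emptyset$ of Corollary \ref{NoFill}. For Theorem \ref{Main2} we use two pairs $(N,S)$ such that $N\setminus S$ embeds in a ball:

\smallskip
(I) $N$ is the round $S^n$ and $S=S^a\sqcup S^b$ is a pair of complementary great spheres, with $a=\lfloor\frac{n-1}2\rfloor$ and $b=n-1-a$. For $n\geq5$ the codimensions are at least $a+1\geq\frac{4n}{n+2}$.

(II) $N=\HP^2\times S^b(R)$ and $S=(\{pt\}\sqcup\HP^1)\times S^b(R)$, where $\HP^1$ is the cut locus of the point. Here $a=7$ and $b=n-8$, and the codimensions are eight and four. If $b=0$ we read $S^b$ as a point.

\smallskip
In both cases $N\setminus S=S^a\times S^b\times(0,\frac\pi2)$ and $h=dt^2+h_t$. In (I), $h_t=\cos^2t\,g_{S^a}+\sin^2t\,g_{S^b}$. In (II), the factor $S^7$ carries a round metric with its Hopf fibers shrunk. So each $h_t$ is PSC and can be joined through PSC metrics to any product of round metrics. Let $S^b\times\R^{a+1}\subset M$ be the tubular neighborhood of a standard sphere in a coordinate ball. We embed $K_\eps$ in it as a shell on which the radius increases with $t$. Any extension of $h|_{K_\eps}$ to $M$ then $\eps$-contains $(N,S)$.

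\begin{lemma}\label{Isotopy}
Every component of $\Rp(M)$ contains a metric for which such a shell is isometric to $(K_\eps,h)$. The same holds for finitely many shells in disjoint balls.
\end{lemma}

\begin{proof}
Since $a+1\geq3$, every component contains a metric which near $S^b$ is the product of a round metric and a torpedo metric; this is Chernysh's theorem (see \cite{EF}). Such a metric contains a cylinder over a product $k_0$ of round metrics on $S^a\times S^b$.

The Gromov-Lawson bending \cite{GrL} at both ends of $N\setminus S$, outside $K_\eps$, gives a PSC metric $dt^2+h_{\sigma(t)}$ with $\sigma$ constant near the ends. Precede it by a slow PSC path starting at $k_0$, and follow the result by its mirror image. We get a PSC metric $dt^2+k_t$ containing $K_\eps$, where $k_t$ is a loop of PSC metrics which retraces itself. For $T\geq1$,
\[
R_{T^2dt^2+k_t}=T^{-2}R_{dt^2+k_t}+(1-T^{-2})R_{k_t}>0 .
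\]
When $T$ is large we can contract the loop along itself keeping PSC. Hence inserting $dt^2+k_t$ into the cylinder does not change the component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
Since $\chi(\HP^2)=3$ is odd, $\HP^2$ is not a boundary. Part (ii) therefore follows from Corollary \ref{NoFill} and Lemma \ref{Isotopy}, applied to (II).

For (i), apply Theorem \ref{Collar} to the disjoint union of $m$ copies of (I), with shells in disjoint balls of $M$. In the $j$-th copy let
\[
\alpha_j=S^a\times\{*\}\times\{\tfrac\pi3\},\qquad\beta_j=\{*\}\times S^b\times\{\tfrac\pi6\}.
\]
In $N$ these spheres bound disjoint disks, lying in $\{t\geq\frac\pi3\}$ and $\{t\leq\frac\pi6\}$. Place the disks at height $\lambda$, join them to height zero by cylinders, and apply $\Phi$. Thus the $2m$ spheres bound pairwise disjoint disks in $\overline X$.

In $M$, however, $\alpha_j$ and $\beta_j$ form a Hopf link in the $j$-th ball. Cap them off in an exterior collar over that ball. We obtain cycles $\hat\alpha_j$ and $\hat\beta_j$ of dimensions $a+1$ and $b+1$ with $\hat\alpha_j\cdot\hat\beta_l=\delta_{jl}$ mod $2$. So the classes $\hat\alpha_j$ are independent in $H_{a+1}(X;\mathbb Z_2)$. Lemma \ref{Isotopy} completes the proof.
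\end{proof}

In particular, Theorem \ref{Main} holds for $n\geq5$.

\section{The four-sphere}\label{SecFour}

Let $\Gamma\subset SU(2)$ be the binary icosahedral group, of order $120$, and let $P=S^3/\Gamma$ be the round Poincar\'e sphere. It is the five-fold cyclic cover of $S^3$ branched over the trefoil, and the deck transformation is an isometry. Let $N_\ell$ be its mapping torus of length $\ell$, with circle coordinate $t$, and let $S$ be the circle through a fixed point. By Zeeman's theorem on twist-spun knots \cite{Z}, surgery on $S$ with a suitable framing gives $S^4$. We will show that spin fillings of the resulting metrics would converge to the orbifold $\HH^5/\Gamma$, and then that this is impossible.

\begin{lemma}\label{Metrics}
Given $\ell_i\to\infty$ and $\eps_i\to0$, there are PSC metrics $h_i$ on $S^4$ which $\eps_i$-contain $(N_{\ell_i},S)$, and whose Yamabe constants have a positive lower bound. Moreover, for any $y_i\in N_{\ell_i}$ there are $\gamma_i\in[h_i]$ such that $R_{\gamma_i}\geq12$, $\Vol(\gamma_i)\to\omega_4/120$, and $\gamma_i$ converges in $C^2_{loc}$ to the round metric $\cosh^{-2}t\,(dt^2+g_P)$ on the pointed limit $(P\setminus pt)\times\R$ at $y_i$. All this persists under sufficiently small perturbations of each $h_i$.
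\end{lemma}

\begin{proof}
Let $\mu\ll\eps_i$, and let $q=(\mu/\varrho)^{1/2}$, cut off to vanish for $\varrho\geq\eps_i$. The metric $(1+q)^4g_P$ has scalar curvature $(1+q)^{-5}(6+6q-8\Delta q)$, and $-8\Delta q\geq q\varrho^{-2}$ inside the cut-off region. So for small $\mu$ its scalar curvature is at least $6-\eps_i$, and at least $c\mu^{-2}$ where $\varrho\leq4\mu$. It is asymptotic to a cylinder over $S^2(\mu)$, and we make it exactly cylindrical far out. Close up the mapping torus with an $S^2(\mu)$-bundle with connection over a disk, and let $\mu$ be very small. This defines $h_i$.

The part $\varrho\geq\mu$ is uniformly bi-Lipschitz to a subset of $N_{\ell_i}$. The complement of $\{\varrho\geq4\mu\}$ has bounded geometry at scale $\mu$, and $R\geq c\mu^{-2}$ there. A cut-off on the overlap now gives the uniform Yamabe inequality.

Let $\gamma_i=v^2h_i$, where $v(t)>0$ solves $-v''+(1-\frac{\eps_i}6)v=2v^3$, has least period $\ell_i$, and is maximal at $t(y_i)$. Then $v\to1/\cosh t$ and $R_{\gamma_i}\geq12$. Over the disk any fixed positive extension of $v$ works once $\mu$ is small. After a perturbation we rescale $\gamma_i$ slightly.
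\end{proof}

\begin{lemma}\label{Develop}
Let $Y$ be a noncollapsed limit of complete Einstein $5$-manifolds whose Einstein constants tend to $0$ or $-4$. If the Weyl tensor $W$ vanishes on a non-empty open part of the regular set, then $Y$ is a quotient of $\mathbb M=\R^5$ or $\HH^5$ by a discrete group of isometries.
\end{lemma}

\begin{proof}
By analyticity the regular set has constant curvature. Let $\hat Y$ be its holonomy cover and $\operatorname{dev}:\hat Y\to\mathbb M$ the developing map. Fix a solid geodesic triangle in $\mathbb M$ with a frame at one vertex. We claim that it develops into the regular set from almost every frame of $Y$. If it fails to do so from some frame, then one of the $O(\eta^{-2})$ points of an $\eta$-net develops radially to a point within $C\eta$ of the singular set. Radial development preserves the measure on frames, so locally such frames have measure $O(\eta^{-2}\eta^4)$. The claim follows.

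Hence for almost every $x\in\hat Y$, almost every broken geodesic from $x$ can be straightened one triangle at a time. So almost every point of $\hat Y$ is joined to $x$ by a geodesic. It follows that $\operatorname{dev}$ is injective and that its image contains almost every segment. Thus $\mathbb M$ is the completion of $\hat Y$.
\end{proof}

Suppose now that the case $n=4$ of Theorem \ref{Main} is false. After a perturbation, each $h_i$ has a spin filling $X_i$. By \eqref{sub} and the Yamabe bound, $\theta\geq c>0$ on $X_i$. Let $\Sigma_i$ and $\CC_i$ be as in Proposition \ref{Core}. The next proof is a stability version of the argument of \cite{HM}.

\begin{proposition}\label{Rigid}
For any $x_i\in\CC_i$, the spaces $(X_i,x_i)$ subconverge to $\HH^5/\Gamma$.
\end{proposition}

\begin{proof}
We may assume $x_i=\Phi(y_i,\lambda)$. Take $\gamma_i$ as in Lemma \ref{Metrics}, and let $V>0$ solve $\Delta V=5V$ with $V=x^{-1}+O(x)$. By \cite{Lee,Q}, the function $Q=V^2-|\nabla V|^2$ satisfies $\Delta Q=-2|\nabla^2V-Vg|^2$ and has boundary value $R_{\gamma_i}/12$. Hence $Q\geq1$. The compactification $\bar g=(1+V)^{-2}g$ has scalar curvature $20(Q-1)$, boundary metric $\gamma_i$, and mean curvature $4$.

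The manifold $(P\setminus pt)\times\R$ has a unique spin structure, and its round metric has a Killing spinor. The omitted arc in $S^4/\Gamma$ has zero capacity. Cutting off, we see that the Dirac operator of $\gamma_i$ has a unit eigenspinor with eigenvalue in $(0,2+o(1)]$. Let $\psi$ be the $\bar g$-harmonic spinor with these Atiyah-Patodi-Singer data, and let $f=|\psi|$. Then $\oint f^2\geq1$, and the spinorial Reilly formula \cite{HMZ} gives
\begin{equation}\label{reilly}
\int\big(|\bar\nabla\psi|^2+5(Q-1)f^2\big)dV_{\bar g}\to0 .
\end{equation}
In terms of $g$, this implies $\int V^{-3}|\nabla f|^2+V^{-5}(Q-1)f^2\to0$. We integrate $f^2$ against the identities
\begin{equation}\label{divs}
\dv(V^{-5}\nabla V)=5V^{-6}Q,\qquad\dv(V^{-6}\nabla V)=6V^{-7}Q-V^{-5}.
\end{equation}
With $I=\int V^{-5}f^2$, they give $1\leq5I+o(1)(1+I)$ and $I\leq6\int V^{-7}f^2+o(1)(1+I)$. Hence $\int_{\{V\leq4\}}f^2\geq c$. By a covering argument there are points $q_i$ with $V(q_i)\leq4$ such that, after normalizing $\int_{B_1(q_i)}f^2=1$, the integral \eqref{reilly} over $B_R(q_i)$ tends to zero for every $R$.

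Since $|\nabla\log V|\leq1$, we have $u_{q_i}\leq2V(q_i)\leq8$ with respect to $\gamma_i$. Also $\int u_{q_i}^4\geq c$, and no volume of $\gamma_i$ is lost in the limit. So $u_{q_i}$ has a non-zero limit at $y_i$, and $d(q_i,x_i)$ is bounded by Proposition \ref{Core}.

Let $Y$ be the limit of $(X_i,x_i)$. By the Poincar\'e inequality $f$ tends to a non-zero constant. Hence on the regular set $Q=1$, $\nabla^2V=Vg$, and $\bar g$ has a parallel spinor. In dimension five this gives a non-zero $\bar g$-parallel vector field. Both this field and $\nabla V$ annihilate $W$. They are independent somewhere, because $\bar\nabla^2\frac{V-1}{V+1}=2\bar g$. There $W$ is a Weyl tensor on a three-dimensional space, so it vanishes.

By Lemma \ref{Develop}, $Y=\HH^5/G$. The function $V$ lifts to $\cosh d(o,\cdot)$ for some point $o$, so $G$ is finite, and the parallel spinor shows that $G\subset SU(2)$. Integrating the first identity in \eqref{divs} and using Fatou's lemma gives $\omega_4/|G|\leq\lim\Vol(\gamma_i)$. Thus $|G|\geq120$.

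Since the $y_i$ were arbitrary, all points of $\CC_i$ lie within a uniform distance of points whose unit balls have volume ratio less than $1/100$. So in $Y$ the limit of $\CC_i$ lies in a bounded neighborhood of the singular axis. The complement of this neighborhood is contained in the limit of $\Phi(A)$, which lies in the regular set and has fundamental group $\Gamma$. Therefore the identity of $G$ factors through $\Gamma$, and $G\cong\Gamma$.
\end{proof}

Points converging to the axis cannot lie in $\Phi(A)$, so they lie in $\CC_i$. The following result therefore completes the proof of Theorem \ref{Main}.

\begin{proposition}\label{NoSmooth}
There is no sequence of complete spin $5$-manifolds $X_i$ with $Ric=-4g$ and compact domains $\CC_i$ such that the injectivity radius is at least one on $\partial\CC_i$, its minimum on $\CC_i$ tends to zero, and $(X_i,x_i)$ subconverges to $\HH^5/\Gamma$ for all $x_i\in\CC_i$.
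\end{proposition}

\begin{proof}
Suppose that there is one. We drop the index $i$, which is always large. We will construct an almost Killing spinor whose error remains small at the largest scale $\rho$ at which the singularity is smoothed. The flow of its vector field will then produce a larger such scale.

\smallskip
\emph{Step 1: the neck.} Let $E=\R\times\R^4/\Gamma$. Fix a small $\kappa$, and then a small $r_0$. Call $x$ a \emph{$\kappa$-neck point} if for some $\sigma\leq2r_0$ the space $(X,\sigma^{-2}g,x)$ has pointed Gromov-Hausdorff distance less than $\kappa$ from $E$, based at distance one from the axis. The metrics are then smoothly close away from the axis. Let $r(x)$ be the average length of the twelve shortest oriented geodesic loops at $x$, divided by $2\sin\frac\pi{10}$. This function is smooth, and in $E$ it is the distance to the axis.

By hypothesis, some component of $\{r=r_0\}$ is a closed hypersurface in $\CC_i$. It bounds a compact tube $\Omega$ which converges everywhere to a tube about the axis of $\HH^5/\Gamma$. Follow the level sets of $r$ inward as long as they consist of $\kappa$-neck points, and let $\rho$ be the infimum of the levels reached. Then $0<\rho\to0$. We call the region swept out the \emph{neck}, and we include the rest of $\Omega$ in each set $\{r\leq K\rho\}$.

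Every blow-up limit at points of the neck has volume ratios at least $1/120$. If it is flat on an open set, then by Lemma \ref{Develop} it is $\R^5/G$ with $\Gamma\subset G$ and $|G|\leq120$, so it is $E$. By the definition of $\rho$, some point of the neck with $r\leq2\rho$ is not a $\kappa/2$-neck point. The blow-up there is not $E$, so it is not flat on any open set. Hence for each $K\geq1$ there are $\kappa'>0$ and points $x_*$ with
\begin{equation}\label{nonflat}
8K\rho\leq r(x_*)\leq9K\rho,\qquad r^2|W|(x_*)\geq\kappa' .
\end{equation}

\smallskip
\emph{Step 2: the spinor.} The orbifold $\HH^5/\Gamma$ has a spinor $\psi_0$ with $\nabla_Y\psi_0=\frac{\sqrt{-1}}2Y\cdot\psi_0$ and $|\psi_0|^2=e^t\cosh d(\cdot,\text{axis})$, where $t$ is arclength along the suitably oriented axis. The length $\ell$ of $\Omega$ tends to infinity and the isometry group of $P$ is connected, so any twist of the tube can be spread out. Thus, up to smoothly small errors, the shell $\{r\geq r_0/2\}$ is the corresponding shell in $\HH^5/\Gamma$ modulo translation by $\ell$. Extend $t$ to a map $\Omega\to\R/\ell\mathbb Z$ with $|\nabla t|\leq\frac32$, and with $|\nabla^2t|\leq C/r$ on the neck.

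We work with sections on the infinite cyclic cover which, like $\psi_0$, are multiplied by $\pm e^{\ell/2}$ under the deck transformation. Put
\[
|w|_t=e^{-t/2}|w|,\qquad\|w\|^2=\sup_{t_1}\int_{\{|t-t_1|\leq1\}}|w|_t^2 .
\]
Let $D$ be the Dirac operator on spinors or on spinor-valued $1$-forms, and let $D_c=D+\sqrt{-1}\,c$. We use the elliptic boundary condition $\nu\cdot w=\sqrt{-1}\,w$, where $\nu$ is the outward normal. Under this condition Green's formula gives
\[
\operatorname{Im}\int e^{2h}\langle D_cw,w\rangle\geq\int(c-|\nabla h|)e^{2h}|w|^2 .
\]
Taking $h=-\frac t2-\frac14|t-t_1|$, for which $|\nabla h|\leq\frac98$, we find
\begin{equation}\label{L2}
\|w\|\leq C\|D_cw\|\qquad(c\geq\tfrac32).
\end{equation}
The adjoint problem is treated in the same way, so $D_c$ is invertible. Since the axis has codimension four, the argument also shows:
\begin{equation}\label{Liou}
\text{on the limit tube, the problem $D_cw=0$, $|w|_t\leq C$ has only the zero solution.}
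\end{equation}

Solve $D_{5/2}\psi=0$ on $\Omega$ with $\psi-\psi_0$ satisfying the boundary condition. Then $|\psi|$ is subharmonic, so $|\psi|_t\leq C$ by \eqref{L2}. By \eqref{Liou}, $\psi\to\psi_0$ smoothly away from the axis. Let
\[
\chi(Y)=\nabla_Y\psi-\tfrac{\sqrt{-1}}2Y\cdot\psi ,
\]
and let $0<\delta\to0$ bound the weighted $C^{10}$ norm of $\chi$ on the shell. The Einstein equation gives $\sum e_j\cdot R(e_j,Y)\psi=-2Y\cdot\psi$, and commuting derivatives yields
\begin{equation}\label{RS}
D_{3/2}\chi=0 .
\end{equation}

By \eqref{RS} and the refined Kato inequality $|\nabla W|^2\geq\frac32|\nabla|W||^2$ of \cite{BKN}, both $f=|\chi|$ and $f=|W|^{1/2}$ satisfy $\Delta f\geq-C(1+|W|)f$. On the neck $r^2|W|$ is small, and $\Delta r^{-\beta}$ is close to $-\frac34r^{-\beta-2}$ for $\beta=\frac12,\frac32$. The weight $e^{-t/2}$ adds only lower order terms, and $r|\chi|_t\leq C$ by interior estimates. With these two barriers the maximum principle gives
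\begin{equation}\label{decay}
r^2|W|\leq C\big(\rho/r+r\big),\qquad r|\chi|_t\leq C\big((\rho/r)^{1/2}+\delta r^{1/2}\big),
\end{equation}
together with the corresponding derivative bounds. Integrating inward from $r=r_0$, we get $|\psi|_t\geq\frac12$ on $\mathcal N=\{r\geq K\rho\}$ if $K$ is large.

\smallskip
\emph{Step 3: a comparison orbifold.} Let $\Psi=\Psi(K)\geq K^{-1/2}$ denote a quantity which tends to zero as $K\to\infty$. By \eqref{decay} and Step 1, near $r=K\rho$ the rescaled metric is smoothly $\Psi$-close to $E$, and $\psi$ is relatively $\Psi$-close to a constant $\Gamma$-invariant spinor. Cover this level by a cyclic chain of charts, and adjust the transition maps to be isometries of $E$ near $r=K\rho/2$. Replace $\{r\leq K\rho/2\}$ by the corresponding pieces of $E$, and extend $g$, $\psi$, $r^2$ and $t$ by a partition of unity. We obtain a compact spin orbifold $\tilde\Omega\supset\mathcal N$ on which $\psi$ has no zeros. Put
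\[
\tr=(r^2+K^2\rho^2)^{1/2},\qquad\omega=\Psi\,(K\rho/\tr)^{1/2}+\tr^{1/2}.
\]
At scale $\tr$, the curvature of $\tilde\Omega$ and $\nabla\psi/|\psi|$ are $O(\omega)$, together with as many derivatives as we need. The constants do not depend on $K$.

The group $Spin(5)$ acts transitively on unit spinors, with stabilizer $SU(2)$. So $\hat\psi=\psi/|\psi|$ defines an $SU(2)$-structure on $\tilde\Omega$. Let $\nabla'$ be its canonical connection: $\nabla'\hat\psi=0$, and $\nabla-\nabla'$ is linear in $\nabla\hat\psi$. Its torsion and its curvature $R'$ are $O(\omega)$ at scale $\tr$. Let $D'$ be its Dirac operator on spinor-valued $1$-forms. On $\mathcal N$ we have
\[
D_{3/2}=D'+b_0+b(\chi/|\psi|),
\]
where the endomorphism $b_0$ and the linear map $b$ are built algebraically from $\hat\psi$. In particular they are defined and $\nabla'$-parallel on $\tilde\Omega$.

Under $SU(2)$, the spinor-valued $1$-forms split into four trivial summands and irreducible summands of dimensions two and three. The group $\Gamma$ has no fixed vectors in the latter. Accordingly we write
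\begin{equation}\label{split}
\zeta=\sum_{j=1}^4q_jm_j+\zeta^\perp,
\end{equation}
where the $m_j$ are $\nabla'$-parallel. They are universal polynomials in $\hat\psi$, namely $Y\mapsto Y\cdot\hat\psi$, $Y\mapsto\langle Y\cdot\hat\psi,\hat\psi\rangle\hat\psi$, and their quaternionic conjugates.

\smallskip
\emph{Step 4: a Lipschitz estimate.} Call a spinor-valued $1$-form $\sigma$ on $\tilde\Omega$ \emph{admissible} if $|\sigma|_t\leq\delta^{1/2}$ and $\tr^k|\nabla'^k\sigma|_t\leq\omega$ for $k=1,2,3$. Let $B=b_0+b(\sigma/|\psi|)$, so that $|B|\leq C$ and $\tr^k|\nabla'^kB|\leq C\omega$. We claim that if $K$ is large, there is a solution of
\[
D'\zeta+B\zeta=0\quad\text{on }\tilde\Omega
\]
such that $\zeta-\chi$ satisfies the boundary condition and
\begin{equation}\label{Lip}
|\zeta|_t\leq C\delta,\qquad|\zeta^\perp|_t\leq C\delta\tr,\qquad\tr^{k-1}|\nabla'^k\zeta|_t\leq C\delta\quad(k=1,2,3).
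\end{equation}

Given a solution, let $\Lambda=\delta+\sup(|\zeta|_t+|\nabla'\zeta|_t)$. Parallel transport around loops of length $O(\tr)$ which generate $\Gamma$ gives $|\zeta^\perp|_t\leq C\Lambda\tr$. Elliptic estimates near a point $x$, applied to $\zeta-\sum q_j(x)m_j$, give $\tr^{k-1}|\nabla'^k\zeta|_t\leq C\Lambda$. So we must show that $\Lambda\leq C\delta$.

Apply $\nabla'D'$ to the equation and use the Weitzenb\"ock formula. The terms in which $\zeta$ is not differentiated involve either derivatives of $B$, or $R'$ and $\nabla'R'$. The last two annihilate the $m_j$, so they act only on $\zeta^\perp$. Every term is therefore $O(\Lambda\omega\tr^{-2})$, and weakly
\[
\Delta|\nabla'\zeta|_t\geq-C\Lambda\,\omega\,\tr^{-2}.
\]
The function $h=\Psi\,(K\rho/\tr)^{1/2}-\tr^{1/2}$ satisfies $-\Delta h\geq c\,\omega\tr^{-2}$. By the maximum principle, for small fixed $r_1$,
\[
\sup_{\tr\leq r_1}\big(|\zeta|_t+|\nabla'\zeta|_t\big)\leq\sup_{\tr=r_1}|\zeta|_t+\sup_{\tr=r_1}|\nabla'\zeta|_t+C(\Psi+r_1^{1/2})\Lambda .
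\]
We now fix $K$ and $r_1$ so that the last term is at most $\Lambda/2$. If $\Lambda/\delta\to\infty$, then $\zeta/\Lambda$ has a non-zero limit at suitable base points. Since $\sigma$ and $\chi$ tend to zero away from the axis, this limit contradicts \eqref{Liou}. Thus $\Lambda\leq C\delta$. The same argument shows that the homogeneous problem has only the zero solution. The problem is a zeroth order perturbation of a Dirac problem of index zero, so the claim follows.

\smallskip
\emph{Step 5: the error at scale $\rho$.} We show that for each fixed $K'$,
\begin{equation}\label{key}
\|\chi\|_{\{r\leq K'\rho\}}\leq C(K')\,\delta\rho^2 .
\end{equation}
By \cite{JN}, the set $\{r\leq K'\rho,\ |t-t_1|\leq1\}$ has volume at most $C(K')\rho^4$.

Let $\sigma$ be admissible and let $\zeta$ be as in Step 4. We extend $\zeta$ from $\{r\geq2K\rho\}$ to a section $\bar\zeta$ on the original tube $\Omega$, using \eqref{split}. Cut off $\zeta^\perp$ in $\{K\rho\leq r\leq2K\rho\}$, extend the $q_j$ by local averages at scale $\rho$, and extend $\hat\psi$ by $\psi/\max\{|\psi|,\frac12e^{t/2}\}$. By \eqref{Lip}, $|\bar\zeta|_t\leq C\delta$ and
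\[
|D_{3/2}\bar\zeta|_t\leq
\begin{cases}
C\delta(1+|\chi|_t)&\text{on }\{r\leq2K\rho\},\\
C\delta|\chi-\sigma|_t&\text{on }\{r\geq2K\rho\}.
\end{cases}
\]
By \eqref{L2} and \eqref{RS}, $\|\chi-\bar\zeta\|\leq C\delta(\rho^2+\|\chi-\bar\zeta\|+\|\chi-\sigma\|_{\mathcal N})$. Absorbing the middle term, we obtain
\[
\|\chi-\bar\zeta\|+\|\chi-\zeta\|_{\mathcal N}\leq C\delta\big(\rho^2+\|\chi-\sigma\|_{\mathcal N}\big).
\]
But $\zeta$ is itself admissible, by \eqref{Lip}. Starting from $\sigma=0$ and iterating, we reach an admissible $\sigma$ with $\|\chi-\sigma\|_{\mathcal N}\leq\rho^2$. For this $\sigma$ we have $\|\chi-\bar\zeta\|\leq C\delta\rho^2$, which gives \eqref{key}.

\smallskip
\emph{Step 6: the flow.} Define a real vector field $\xi$ by $\langle\xi,Y\rangle=\sqrt{-1}\langle Y\cdot\psi,\psi\rangle$. Then
\begin{equation}\label{conf}
|\xi|=|\psi|^2,\qquad\nabla\xi=|\psi|^2g+O(|\psi||\chi|).
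\end{equation}
Take $x_*$ as in \eqref{nonflat}, and shift $t$ and rescale $\psi$ so that $t(x_*)=0$. Fix a large $T$ and let $K'=100Ke^T$. Let $\mathcal A$ be the part of $\{\frac12r(x_*)\leq r\leq2r(x_*)\}$ within distance $10\,r(x_*)$ of $x_*$. Flow $\mathcal A$ along $\xi$ until $x_*$ has traveled a distance $T$.

Suppose for the moment that the image stays in $\{2K\rho\leq r\leq K'\rho\}$. There $\xi$ is almost parallel at scale $r$, so it points almost along the axis in every chart. A trajectory therefore spends time $O(\rho)$ in any ball of radius $\rho$. Interior estimates for \eqref{RS} give $|\chi|^2\leq C\rho^{-5}\int_{B_\rho}|\chi|^2$. Hence \eqref{key} shows that $\int|\chi|^2\leq C\delta^2$ along each trajectory, and that $|\psi|$ has oscillation $o(1)$ on each image of $\mathcal A$. By \eqref{conf}, when $x_*$ has traveled a distance $T'\leq T$, the flow multiplies all lengths in $\mathcal A$ by $(1+o(1))e^{T'}$. Since $r$ is determined by the lengths of short loops, it is multiplied by nearly the same factor. By continuity, the image does stay in the stated region.

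After rescaling, $\mathcal A$ and its final image have isometric smooth limits. So at the image of $x_*$ we have $r^2|W|\geq\kappa'-o(1)$, while $e^T\rho\leq r\leq K'\rho$. For large $T$ this contradicts \eqref{decay}.
\end{proof}

\begin{remark}
Two cases are not settled here. We do not know whether $S^n$, $4\leq n\leq7$, has a conformal class with no filling of any topology. Corollary \ref{NoFill} cannot apply to these spheres, since $F$ would be spin and every closed spin manifold of positive dimension at most seven is an unoriented boundary. We also do not know whether some class on $S^3$ with non-positive Yamabe constant has no filling on $B^4$.
\end{remark}

\end{document}
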